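# The AGT correspondence for pure SU(N) gauge theory with an arbitrary surface defect

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the instanton partition function of pure $\mathcal N=2$ $SU(N)$ gauge theory with a surface defect of any parabolic type is the norm of a Whittaker vector for the corresponding $W$-algebra. This was conjectured by Braverman–Feigin–Finkelberg–Rybnikov, Wyllard and Kanno–Tachikawa. We first use Guay's evaluation map to identify the cohomology of rectangular affine Laumon spaces with a Verma module, as conjectured by Kodera and Ueda. We then reach all nilpotent orbits through a contraction theorem for affine $W$-algebras.

## 1. Introduction

Let $p=(p_1,\dots,p_n)$ be a composition of $N$. For $d\in\mathbb Z_{\ge0}^n$, the affine Laumon space $\mathcal P_{p,d}$ parametrizes framed rank $N$ sheaves on $\mathbb P^1\times\mathbb P^1$ with a parabolic structure of type $p$ along a line. The equivariant integrals
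$$Z_{p,d}=\int_{\mathcal P_{p,d}}1$$
are the coefficients of the instanton partition function with a surface defect of type $p$. They are rational functions of $\epsilon_1,\epsilon_2$ and $N$ parameters $a$.

Let $\mathcal W_p=\mathcal W^k(\mathfrak{gl}_N,f)$, where $f$ has Jordan blocks $p_1,\dots,p_n$. The AGT conjecture with surface defects [BFFR, W, KT], which extends [AGT], predicts that $Z_{p,d}$ is the norm of the degree $d$ part of a Whittaker vector in a Verma module of $\mathcal W_p$.

**Previous results.**

- The conjecture holds for $p=(1^N)$ by Braverman [B], and for $p=(N)$ by Schiffmann–Vasserot [SV] and Maulik–Okounkov [MO]; see also [BFN].
- Its finite analogue, in which $d_n=0$, is proved in [BFFR] for monotone $p$. Wyllard [W] and Kanno–Tachikawa [KT] checked further coefficients.
- Shifted affine Yangians act on the cohomology of these spaces [FFNR, FT].
- Kodera and Ueda [KU] used the evaluation map of [Gu, K] to map the affine Yangian to rectangular $W$-algebras. They conjectured that this induces the AGT action. Neguţ treated $p=(1^N)$ in [N1] and a $q$-deformed version of the rectangular action in [N2].
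- For non-rectangular $p$ there are homomorphisms from smaller affine Yangians [U] and a comparison of characters [CDM].

To our knowledge, the partition function identity was open for all $p$ other than $(1^N)$ and $(N)$.

Throughout, $\kappa=k+N$ is a transcendental complex number, and $\epsilon_1=1$, $\epsilon_2=-\kappa$. By homogeneity this is the same as taking $\epsilon_1,\epsilon_2$ generic. The universal Verma module $M_p$, its Whittaker vector $w=\sum_d w_d$ and its Whittaker covector $w^*$ are defined in Section 4.

**Theorem A.** *Let $p$ be any composition of $N\ge2$ with positive parts. There are nonzero constants $c_1,\dots,c_n\in\mathbb C$ such that*
$$w^*(w_d)=c_1^{d_1}\cdots c_n^{d_n}\,Z_{p,d}\qquad\text{for all }d\in\mathbb Z_{\ge 0}^n.$$

The constants only reflect the normalization of the Whittaker eigenvalues. Rescaling those eigenvalues makes all $c_i$ equal to $1$.

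**Theorem B.** *Let $p=(\ell^n)$ with $n\ge3$, and let $H_p$ be the localized equivariant cohomology of $\bigsqcup_d\mathcal P_{p,d}$.*

1. *There is an isomorphism $M_p\cong H_p$ of modules over the affine Yangian, which acts on $M_p$ through the modes of $\mathcal W_p$.*
2. *If $\ell\ge3$, then up to rescaling the Whittaker eigenvalues, $w$ is the sum of the fundamental classes and $w^*$ is integration.*

The passage from Theorem B to Theorem A rests on Theorem 3.1. It says that when one coordinate of the highest weight tends to infinity, a $W$-algebra of $\mathfrak{gl}_{N+1}$ contracts to a $W$-algebra of $\mathfrak{gl}_N$ tensored with free fields.

For non-rectangular $p$ the cohomology is larger than the Verma module [KT, §3.2]. In that case we prove the partition function identity, but we do not construct the action on intersection cohomology that [BFFR] also predicts.

Recognizing Whittaker vectors by degree follows [B, BFN]. Separating framing parameters at infinity is familiar from [MO]. Theorem 3.1 is similar in spirit to Losev's local decomposition theorem for finite $W$-algebras [Lo].

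## 2. Definitions and quoted results

In auxiliary statements we allow parts $p_i=0$. A *cell* is a pair $(i,c)$ with $1\le c\le p_i$; it lies in row $i$ and column $c$. Attach an indeterminate $a_{i,c}$ to each cell and put $\mathbb K=\mathbb C(a)$. Let $\alpha_1,\dots,\alpha_n$ be the standard basis of $\mathbb Z^n$. Subscripts of $p_i,d_i,\alpha_i$ are read modulo $n$. Set
$$\delta_p^+(d)=\sum_i d_ip_{i+1},\qquad \delta_p^-(d)=\sum_i d_ip_i .$$
Then $\dim\mathcal P_{p,d}=\delta_p^+(d)+\delta_p^-(d)$.

### 2.1. The partition function

We recall the localization formula [KT, §2.4]. The torus fixed points are the families $\mu=(\mu^{i,c})$ of Young diagrams indexed by cells. For a box $(x,y)\in\mu^{i,c}$, with $x,y\ge0$, write $i+y=j+nm$ with $1\le j\le n$. The box has *colour* $j$ and *content* $a_{i,c}-x+m\kappa$. The point $\mu$ lies in $\mathcal P_{p,d}$ when it has $d_j$ boxes of each colour $j$.

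Let $V_j$ be the multiset of contents of colour $j$, and let $A_j=\{a_{j,c}\}_c$. Extend both to $j\in\mathbb Z$ by subtracting $\kappa$ from every element when $j$ increases by $n$. Identify a multiset with its character $\sum z^\chi$, and let $*$ negate exponents. The tangent character is
$$T_\mu=\sum_{i=1}^n\Big(A_i^*V_i+zV_i^*A_{i+1}-(1-z)V_i^*(V_i-V_{i+1})\Big).\tag{2.1}$$
Let $e(\mu)$ be the product of its exponents after cancellation. Then $Z_{p,d}=\sum_\mu e(\mu)^{-1}$.

### 2.2. The W-algebra

Index the matrix units of $\mathfrak g=\mathfrak{gl}_N$ by pairs of cells. Put
$$\deg e_{(i,c),(j,c')}=c-c',\qquad f=\sum e_{(i,c),(i,c+1)} .$$
This is a good grading for $f$; in particular $\operatorname{ad}f$ is injective on $\mathfrak g_{>0}$. The subalgebra $\mathfrak g_0$ has one general linear summand per column, with basis $E_{ij}^{[c]}=e_{(i,c),(j,c)}$.

There is a second grading, the *charge*. For $i\le j$ the element $e_{(i,c),(j,c')}$ has charge $\alpha_i+\dots+\alpha_{j-1}$, and its transpose has the opposite charge.

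Let $\tau(u,v)=\kappa\operatorname{tr}(uv)-\frac12\operatorname{tr}_{\mathfrak g_0}(\operatorname{ad}u\operatorname{ad}v)$ on $\mathfrak g_0$, extended by zero to $\mathfrak g_{\le0}$. The Kac–Wakimoto complex $C$ ([KW]; see [Ge, §2.2]) is freely generated by even fields $J^u$, $u\in\mathfrak g_{\le0}$, and odd fields $\varphi^v$, $v\in\mathfrak g_{<0}$, with
$$[J^u{}_\lambda J^v]=J^{[u,v]}+\lambda\tau(u,v),\qquad [J^u{}_\lambda\varphi^v]=\varphi^{[u,v]},\qquad[\varphi^u{}_\lambda\varphi^v]=0 .$$
Generators with superscripts outside these ranges are zero. For $u\in\mathfrak g_{-j}$, the *weights* of $J^u$ and $\varphi^u$ are $j+1$ and $j$. The differential $Q$ is an odd derivation preserving weight and charge. For a matrix unit $u$,
$$QJ^u=\varphi^{[f,u]}+\sum_\beta :J^{[u,u_\beta]}\varphi^{u^\beta}:+\,c_u\,\partial\varphi^u .\tag{2.2}$$
Here $u_\beta$ runs over the matrix units of $\mathfrak g_{>0}$, $u^\beta$ is its transpose, and $c_u\in\mathbb C$. Other sign conventions amount to $f\mapsto-f$, which does not affect the Miura image below.

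Let $C^0$ be the subalgebra generated by the $J^u$. Then $\mathcal W_p=\ker Q|_{C^0}$. The *Miura map* sends $J^u$ to zero for $u\in\mathfrak g_{<0}$. Its target is the affine vertex algebra $V(\mathfrak g_0)$ of level $\tau$.

For a vertex algebra $V$, let $C_2(V)$ be the span of the products $:(\partial A)A':$. The class of an element modulo $C_2(V)$ is its *symbol*. We regard the symbol of $J^u$ as the function $y\mapsto\operatorname{tr}(uy)$ on $f+\mathfrak g_{\ge0}$.

We use three known results.

**(W1)** [KW] The algebra $\mathcal W_p$ is freely generated by fields $X_{ij}^{(r)}$ of weight $r$, where $p_j-\min(p_i,p_j)<r\le p_j$. The field $X_{ij}^{(r)}$ has the charge of $E_{ij}^{[1]}$.

**(W2)** [DK, Ly]; see also [BK]. Put $G_{>0}=\exp\mathfrak g_{>0}$. The variety $f+\mathfrak g_{\ge0}$ is equivariantly the product of $G_{>0}$ and an affine space. Taking symbols identifies $\mathcal W_p/C_2(\mathcal W_p)$ with $\mathbb C[f+\mathfrak g_{\ge0}]^{G_{>0}}$. Restriction of these invariants to $f+\mathfrak g_0$ is injective.

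**(W3)** [Ge, Theorem A] Let $\mathcal E$ be the Weyl module of $V(\mathfrak g_0)$ induced from $\mathfrak g_{-1}$, with top vectors $\varphi^v$ and the Sugawara translation operator. The Miura map identifies $\mathcal W_p$ with the kernel of the screening operator
$$S=(\varphi^f)_{(0)}:V(\mathfrak g_0)\to\mathcal E .$$
The product here is defined by skew-symmetry. Thus $S$ is a derivation and $SJ^u=\varphi^{[f,u]}$.

## 3. Contracting a W-algebra

Let $p'$ be obtained from $p$ by adding a cell $\star$ at the end of one row. In this section $\mathfrak g$, $C$ and $Q$ belong to $p'$, whose nilpotent element we call $f'$. Put $s=e_{\star,\star}$ and
$$\mathfrak g=\mathfrak l\oplus\mathfrak m,\qquad \mathfrak l=\mathfrak{gl}_N\oplus\mathbb Cs,\qquad\mathfrak m=[s,\mathfrak g].$$
Then $f'=f+f_{\mathfrak m}$, where $f\in\mathfrak l$ is the nilpotent element of $p$ and $f_{\mathfrak m}\in\mathfrak m$.

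### 3.1. Statement

Let $t$ be a variable of weight $-\frac12$. In $C[t^{\pm1}]$ put
$$\tilde J^u=J^u-t^{-2}\operatorname{tr}(su)\quad(u\in\mathfrak l),\qquad B^u=tJ^u,\quad\psi^u=t^{-1}\varphi^u\quad(u\in\mathfrak m).$$
These fields, together with $\varphi^v$ for $v\in\mathfrak l$, have brackets that are linear over $\mathbb C[t]$. The only brackets that change form are
$$[B^u{}_\lambda B^v]=\operatorname{tr}(s[u,v])+t^2\big(\tilde J^{[u,v]}+\lambda\tau(u,v)\big),$$
$$[B^u{}_\lambda\psi^v]=\varphi^{[u,v]},\qquad[B^u{}_\lambda\varphi^v]=t^2\psi^{[u,v]}.$$
So they freely generate a $\mathbb C[t]$-form $C_t$. Put $\bar C=C_t/tC_t$.

Substitution in (2.2) shows that $Q$ preserves $C_t$ and induces
$$\begin{aligned}
\bar Q\tilde J^u&=\varphi^{[f,u]}+\sum_{u_\beta\in\mathfrak l}:\tilde J^{[u,u_\beta]}\varphi^{u^\beta}:+\sum_{u_\beta\in\mathfrak m}:B^{[u,u_\beta]}\psi^{u^\beta}:+\,c_u\partial\varphi^u,\\
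\bar QB^u&=\psi^{[s,u]}+\sum_{u_\beta\in\mathfrak l}:B^{[u,u_\beta]}\varphi^{u^\beta}: .
\end{aligned}\tag{3.1}$$

In $\bar C$, the fields $B^u$ with $u\in\mathfrak m_0$ have weight $\frac12$ and generate a $\beta\gamma$-system $\mathcal B$. For $\zeta\in\mathfrak m$ put $q(\zeta)=\frac12[\zeta,[s,\zeta]]$. Since $(\operatorname{ad}s)^2=1$ on $\mathfrak m$,
$$q(\zeta+[y,s])=q(\zeta)+[y,\zeta]+\tfrac12[y,[y,s]]\qquad(y,\zeta\in\mathfrak m).\tag{3.2}$$
For $u\in\mathfrak l_0$, let $\Gamma^u\in\mathcal B$ be the weight one field with symbol $\zeta\mapsto\operatorname{tr}(u\,q(\zeta))$. By (3.2), $[\Gamma^u{}_\lambda B^v]=B^{[u,v]}$. By Wick's theorem the $\Gamma^u$ are currents of level $-\frac12\operatorname{tr}_{\mathfrak m_0}(\operatorname{ad}u\operatorname{ad}v)$.

This level is exactly the form $\tau$ of $\mathfrak g_0$ minus the form $\tau$ of $\mathfrak l_0$. We therefore have a homomorphism
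$$\pi:\bar C^0\to V(\mathfrak l_0)\otimes\mathcal B,\qquad \tilde J^u\mapsto J^u+\Gamma^u\ \ (u\in\mathfrak l_0),\qquad B^u\mapsto B^u\ \ (u\in\mathfrak m_0),$$
which kills the generators of negative degree. It is an isomorphism on the subalgebra generated in degree zero.

Let $\mathcal H\subset V(\mathfrak l_0)$ be the Heisenberg algebra generated by $J^s$, and put
$$\bar{\mathcal W}=\mathcal W_p\otimes\mathcal H\otimes\mathcal B,\qquad \mathcal W_t=\mathcal W_{p'}[t^{\pm1}]\cap C_t .$$

**Theorem 3.1.** *The map $\pi$ induces an isomorphism $\mathcal W_t/t\mathcal W_t\cong\bar{\mathcal W}$. In particular, each $X\in\bar{\mathcal W}$ of weight $\Delta$ and given charge has a lift in $\mathcal W_t$ of the form*
$$\tilde X=\sum_k t^{2(k-\Delta)}Y_k\qquad\text{(a finite sum)},\tag{3.3}$$
*where $Y_k\in\mathcal W_{p'}$ has weight $k$ and the same charge as $X$.*

### 3.2. Proof

Write $L=\mathcal W_t/t\mathcal W_t$. It is a subalgebra of $\ker\bar Q|_{\bar C^0}$.

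**Step 1: $\pi(L)\subset\bar{\mathcal W}$.**

Let $\mathcal E$ and $S$ be as in (W3), for $\mathfrak l$. The space $(V(\mathfrak l_0)\oplus\mathcal E)\otimes\mathcal B$ is a vertex superalgebra in which $\mathcal E$ is odd and has square zero. Choose bases $b_k,b^k$ of $\mathfrak m_0$ with $\operatorname{tr}(s[b_k,b^{k'}])=\delta_{kk'}$. Extend $\pi$ to $\bar C$ by
$$\varphi^v\mapsto\varphi^v\quad(v\in\mathfrak l_{-1}),\qquad\psi^v\mapsto\sum_k\varphi^{[b_k,v]}\otimes B^{b^k}\quad(v\in\mathfrak m_{-1}),$$
and send the other odd generators to zero.

This respects all brackets. For brackets with $\tilde J^u$, $u\in\mathfrak l_0$, this is equivariance. For brackets with $B^u$, $u\in\mathfrak m_0$, it follows from the choice of bases. All remaining brackets map to zero on both sides.

The map $R=\pi\bar Q-S\pi:\bar C^0\to\mathcal E\otimes\mathcal B$ is a weight-preserving derivation along $\pi$. By (3.1) it kills the generators of degree zero, so it intertwines their modes. Let $A$ be an even generator of negative degree. For $u\in\mathfrak m_0$ and $k\ge0$ we argue as follows.

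- If $A=B^v$, then $B^u_{(k)}A=0$. Hence $R(A)\in\mathcal E\otimes1$. This space has integer weights and $A$ has half-integer weight, so $R(A)=0$.
- If $A=\tilde J^v$, then $B^u_{(k)}A=\delta_{k0}B^{[u,v]}$, which $R$ kills by the first case. Again $R(A)\in\mathcal E\otimes1$. This vector has weight at least $2$ and is killed by all $J^{u'}_{(k')}$ with $u'\in\mathfrak l_0$, $k'\ge1$. At irrational $\kappa$ a Weyl module has no such vector, as the Sugawara operator $L_0$ shows. So $R(A)=0$.

Thus $\pi\bar Q=S\pi$, and (W3) gives $\pi(L)\subset\bar{\mathcal W}$.

**Step 2: $\pi$ is injective on $L$.**

Filter $\bar C$ by giving $\tilde J,B,\psi,\varphi$ the orders $1,\frac12,\frac12,0$, with $\partial$ preserving order. The associated graded algebra is free supercommutative on the generators and their derivatives. The induced differential is (3.1) without the terms $\varphi^{[f,u]}$ and $c_u\partial\varphi^u$.

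Let $P$ be the leading term of a nonzero element of $L$. Suppose that $P$ involves the $k$-th derivative of a generator of degree $-j<0$, and take $(j,k)$ lexicographically maximal. Consider in $\bar QP=0$ the coefficients of the $k$-th derivatives of the odd generators of degree $-j$. They form a square linear system for the partial derivatives of $P$ with respect to the $k$-th derivatives of the even generators of degree $-j$.

The entries of this system are polynomials in the generators of degree zero. Set all of these to zero except the Cartan ones. The matrix becomes diagonal, with entries $\tilde J^{[u,u^{T}]}$ for $u\in\mathfrak l_{-j}$ and $\pm1$ for $u\in\mathfrak m_{-j}$. So its determinant is nonzero, and all these partial derivatives vanish. This is a contradiction.

Hence $P$ involves only generators of degree zero, and $\pi$ does not kill our element.

**Step 3: lifting symbols.**

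Write a point of $f'+\mathfrak g_{\ge0}$ as
$$f'+t^{-2}s+\xi+t^{-1}\zeta,\qquad \xi\in\mathfrak l_{\ge0},\ \zeta\in\mathfrak m_{\ge0}.$$
The symbols of $\tilde J^u$ and $B^u$ are $\operatorname{tr}(u\xi)$ and $\operatorname{tr}(u\zeta)$. The coordinates of $\xi$ in $\mathfrak l_j$ have weight $j+1$, and those of $\zeta$ in $\mathfrak m_j$ have weight $j+\frac12$.

Let $X\in\bar{\mathcal W}$ have weight $\Delta$. By (W2), its symbol is the restriction to $\mathfrak l_0\times\mathfrak m_0$ of a function $P_0(\xi,\zeta)$ of weight $\Delta$ that is a polynomial in

- the $\mathfrak m_0$-component of $\zeta$, and
- functions $h(f+\xi-q(\zeta))$ with $h\in\mathbb C[f+\mathfrak l_{\ge0}]^{\exp\mathfrak l_{>0}}$.

We claim that some element of $\mathcal W_{p'}[t^{\pm1}]$ of weight $\Delta$ has symbol in $P_0+t\,\mathbb C[t,\xi,\zeta]$.

Choose a graded complement $\Sigma$ to $[f,\mathfrak l_{>0}]$ in $\mathfrak l_{\ge0}$. Define $\Theta_t(x,y,\sigma,\zeta_0)=(\xi,\zeta)$ on $\mathfrak l_{>0}\times\mathfrak m_{>0}\times\Sigma\times\mathfrak m_0$ by
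$$e^{\operatorname{ad}x}e^{t\operatorname{ad}y}\big(f'+t^{-2}s+\sigma+t^{-1}\zeta_0\big)=f'+t^{-2}s+\xi+t^{-1}\zeta .$$
This map is polynomial in $t$. It is homogeneous if the coordinates of $x$ in $\mathfrak l_j$ have weight $j$ and those of $y$ in $\mathfrak m_j$ have weight $j+\frac12$. Expanding and using (3.2), we get at $t=0$
$$\zeta=e^{\operatorname{ad}x}(\zeta_0+[y,s]),\qquad f+\xi-q(\zeta)=e^{\operatorname{ad}x}\big(f+\sigma-q(\zeta_0)\big).$$
So $P_0\circ\Theta_0$ depends only on $(\sigma,\zeta_0)$.

The linear part of $\Theta_0$ is $([x,f]+\sigma,\ \zeta_0+[y,s])$, which is bijective. All weights are positive, so $\Theta_0$ is a graded isomorphism. By homogeneity, $\Theta_1$ differs from $\Theta_0$ by terms of higher weight. Thus $\Theta_1$ induces an isomorphism of completed local rings at the origin, with associated graded map $\Theta_0^*$.

Compose $\Theta_1$ with the smooth quotient map $f'+\mathfrak g_{\ge0}\to(f'+\mathfrak g_{\ge0})/G_{>0}$. The composite factors through $\Sigma\times\mathfrak m_0$, which has the same dimension as the quotient. The induced map is therefore étale at the origin. Hence there is an invariant polynomial $P$ with
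$$P\circ\Theta_1\equiv P_0\circ\Theta_0\quad\text{modulo terms of weight}>\Delta .$$
It follows that the Taylor expansion of $P$ at $f'+s$ is $P_0$ plus terms of higher weight.

By (W2), $P$ is the symbol of a sum $\sum_kY_k$ with $Y_k\in\mathcal W_{p'}$ of weight $k$. The element $\sum_kt^{2(k-\Delta)}Y_k$ proves the claim.

**Step 4: surjectivity.**

We use induction on $\Delta\in\frac12\mathbb Z_{\ge0}$. Assume that all elements of smaller weight have homogeneous lifts. By (W2), an element of $\bar{\mathcal W}$ with zero symbol in $V(\mathfrak l_0)\otimes\mathcal B$ lies in $C_2(\bar{\mathcal W})$. If its weight is at most $\Delta$, it is a sum of products $:(\partial A)A':$ with $A,A'$ of weight less than $\Delta$. Lifting the factors gives:

$(\dagger)$ *An element of $\bar{\mathcal W}$ of weight at most $\Delta$ with zero symbol has a homogeneous lift in $\mathcal W_t$ with zero symbol.*

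Given $X$ of weight $\Delta$, let $\hat X\in\mathcal W_{p'}[t^{\pm1}]$ be the element from Step 3. Suppose it has a pole of order $m>0$ relative to $C_t$. The reduction $Y\in L$ of $t^m\hat X$ has weight $\Delta-m/2$ and zero symbol. By Steps 1 and 2 and $(\dagger)$, $Y$ has a lift $\tilde Y$ with zero symbol. Subtracting $t^{-m}\tilde Y$ from $\hat X$ lowers the order of the pole and preserves the symbol.

After finitely many steps $\hat X\in\mathcal W_t$. Then $X-\pi(\hat X\bmod t)$ has zero symbol, so it lifts by $(\dagger)$. Hence $X$ lifts. All maps preserve charge, so we may project the lift to the charge of $X$. $\square$

## 4. Verma modules and Whittaker vectors

### 4.1. Modes

Let $\rho$ be the half-sum of the roots of the $E^{[c]}_{ij}$ with $i<j$. Let $M_p$ be the Verma module over $\mathbb K$ of the affinization of $\mathfrak g_0$, with level $\tau$ and highest weight $a-\rho$. Let $v$ be its highest weight vector and $v^*$ the dual covector.

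We use modes in the cylinder coordinate [Z, §4.2]. Each $A\in V(\mathfrak g_0)$ has modes $A[m]$, $m\in\mathbb Z$. The $J^u[m]$ are the usual generators of the affine Lie algebra, $1[m]=\delta_{m0}$, and
$$\begin{aligned}
(\partial A)[m]&=-mA[m],\qquad [A[m],A'[m']]=\sum_{j\ge0}\frac{m^j}{j!}(A_{(j)}A')[m+m'],\\
(:AA':)[m]&=\sum_{k<0}A[k]A'[m-k]+\sum_{k\ge0}A'[m-k]A[k]+\sum_{j\ge0}\mathsf b_j\,(A_{(j)}A')[m].
\end{aligned}\tag{4.1}$$
The $\mathsf b_j$ are universal constants, with $\mathsf b_0=\frac12$. These rules determine all modes from those of the currents. Up to a constant shift of the highest weight, the modes of $A\in\mathcal W_p$ are the ordinary modes of $A$ plus elements of $\mathcal W_p$ of lower weight.

The *degree* of $A[m]$ is $\operatorname{charge}(A)+m(\alpha_1+\dots+\alpha_n)$. We have $M_p=\bigoplus_{d\ge0}M_{p,d}$, and an operator of degree $\gamma$ maps $M_{p,d}$ to $M_{p,d-\gamma}$. Each mode of a generator $X_{ij}^{(r)}$ is *raising* (positive degree), *lowering* (negative degree), or of degree zero. Write $X_I^+$ and $X_I^-$ for ordered monomials in the raising and lowering modes of the generators, and $\Delta_I$ for the total weight.

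Let $F_k$ consist of the homogeneous operators that agree, on any finite set of graded components, with a $\mathbb C$-linear combination of products of modes of $\mathcal W_p$ of total weight at most $k$. By (4.1),
$$F_kF_{k'}\subset F_{k+k'},\qquad[F_k,F_{k'}]\subset F_{k+k'-1}.\tag{4.2}$$

**Lemma 4.1.** *If $Y\in F_k$, then $Yv=\sum_Ig_I(a)X_I^-v$ with polynomials $g_I$ of degree at most $k-\Delta_I$. The same holds for $v^*Y$ and the covectors $v^*X_I^+$.*

*Proof.* Use induction on $k$. By (4.1) and (4.2), modulo $F_{k-1}$ it suffices to treat a product of generator modes in the order lowering, degree zero, raising. Raising modes kill $v$. A degree zero mode of weight $r$ acts on $v$ by a polynomial of degree at most $r$, since it is a sum of products of at most $r$ current modes. The proof for $v^*$ is the same. $\square$

### 4.2. The limit of the Verma module

Return to the setting of Section 3 and put $a_\star=t^{-2}$. Primes refer to $p'$. Let
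$$\bar M=M_p\otimes\mathrm{Fock}(\mathcal H)\otimes\mathrm{Fock}(\mathcal B),$$
where each Fock vacuum is killed by the modes of positive degree.

**Lemma 4.2.** *Let $X_1,\dots,X_r$ be generators of $\bar{\mathcal W}$, with lifts $\tilde X_j$. Then $v'^*\tilde X_1[m_1]\cdots\tilde X_r[m_r]v'$ lies in $\mathbb K[t]$. Its value at $t=0$ is the vacuum expectation value of $X_1[m_1]\cdots X_r[m_r]$ in $\bar M$.*

*Proof.* The modes of $\tilde J^u$ and $B^u$, for $u\in\mathfrak g_0$, span together with $1$ a Lie algebra over $\mathbb K[t]$. Its degree zero part acts on $v'$ by scalars in $\mathbb K[t]$. Its ordered lowering monomials therefore span an invariant $\mathbb K[t]$-lattice in $M_{p'}$. By (4.1), the modes of all elements of $C_t^0$, acting through the Miura map, preserve this lattice.

Modulo $t$ we obtain modes of $V(\mathfrak l_0)\otimes\mathcal B$ satisfying (4.1). In particular, the operators $J^u[m]=\tilde J^u[m]-\Gamma^u[m]$ satisfy the affine relations of $\mathfrak l_0$ and commute with the modes of $\mathcal B$. It remains to find their highest weight.

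For diagonal $h$, summing over the positive roots $\beta$ of $\mathfrak m_0$,
$$\Gamma^h=-\sum_\beta\frac{\beta(h)}{\operatorname{tr}(s[e_\beta,e_{-\beta}])}:B^{e_\beta}B^{e_{-\beta}}: .$$
Since $\mathsf b_0=\frac12$, the mode $\Gamma^h[0]$ acts on $v'$ by $-\frac12\sum_\beta\beta(h)=(\rho-\rho')(h)$. On $\mathfrak{gl}_N$ the highest weight is thus $(a-\rho')-(\rho-\rho')=a-\rho$. $\square$

**Proposition 4.3.** *The vectors $X_I^-v$ form a basis of $M_p$, and the covectors $v^*X_I^+$ form a basis of its graded dual. Thus $M_p$ is an irreducible Verma module of $\mathcal W_p$.*

We call $M_p$ the universal Verma module.

*Proof.* Use induction on $N$, the case $N=0$ being trivial. Assume the statement for $p$. Then the Gram matrix $\bar G$ between the raising and lowering monomials of $\bar{\mathcal W}$ in degree $d$ is invertible. Its size is $\dim\bar M_d=\dim M_{p',d}$.

By Lemma 4.2, the Gram matrix of the lifted monomials is $\bar G+O(t)$, so it is invertible too. Hence $v'$ generates $M_{p'}$ under $\mathcal W_{p'}$, and $v'^*$ generates its dual. By Lemma 4.1 the ordered monomials span. They are bases because there are $\min(p'_i,p'_j)$ generators $X_{ij}^{(r)}$ and equally many currents $E_{ij}^{[c]}$. $\square$

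### 4.3. Whittaker vectors

Assume that all $p_i>0$. A raising mode of $X_{ij}^{(r)}$ has degree $\gamma=\alpha_i+\dots+\alpha_{b-1}$, with $b>i$ and $b\equiv j$. So
$$r\le p_b\le p_{i+1}+\dots+p_b=\delta_p^+(\gamma).$$
The equality $r=\delta_p^+(\gamma)$ holds only for the *top* raising modes, namely $X_{i,i+1}^{(p_{i+1})}[0]$ for $i<n$ and $X_{n,1}^{(p_1)}[1]$. Their degrees are $\alpha_1,\dots,\alpha_n$.

Likewise, a lowering mode of degree $-\gamma$ has weight at most $\delta_p^-(\gamma)$. Equality holds only for the top lowering modes $X_{i+1,i}^{(p_i)}[0]$ and $X_{1,n}^{(p_n)}[-1]$.

In each degree $\pm d$ there is exactly one ordered monomial in top modes. We call it the top monomial. It has weight $\delta_p^\pm(d)$, and all other monomials have smaller weight.

Define $w\in\prod_dM_{p,d}$ and the functional $w^*$ on $M_p$ by requiring $v^*X_I^+w$ and $w^*(X_I^-v)$ to be $1$ for top monomials and $0$ otherwise.

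By Lemma 4.1, if $Y\in F_k$ has degree $d\ge0$, then $v^*Yw$ is a polynomial in $a$ of degree at most $k-\delta_p^+(d)$. Let $\sigma_k(Y)$ be its homogeneous part of that degree.

**Lemma 4.4.** *Let $Y\in F_k$ and $Y'\in F_{k'}$ have nonnegative degrees $d$ and $d'$.*

1. *$\sigma_{k+k'}(YY')=\sigma_k(Y)\sigma_{k'}(Y')$.*
2. *If $k<\delta_p^+(d)$ then $Yw=0$. If $k=\delta_p^+(d)$ then $Yw=\sigma_k(Y)w$, with $\sigma_k(Y)\in\mathbb C$.*

*The same statements hold for $w^*$, with $\delta_p^-$ and operators of nonpositive degree.*

*Proof.* The map $\sigma_k$ vanishes on $F_{k-1}$. By reordering, its value on a product of generator modes of total weight $k$ is a product of contributions of the factors. A top raising mode contributes $1$. A degree zero mode of weight $r$ contributes the degree $r$ part of its eigenvalue on $v$. Every other mode contributes $0$. This proves (1).

For (2), the degree bound forces $v^*X_I^+Yw=0$ unless $k=\delta_p^+(d)$ and $I$ is top. In that case (1) gives the value $\sigma_k(Y)$. $\square$

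In particular, $w$ is the unique vector with $w_0=v$ that is fixed by the top raising modes and killed by the other raising modes of the generators. It is the Whittaker vector of the conjecture. Its norm $w^*(w_d)$ is the (top, top) entry of the inverse Gram matrix in degree $d$. By Lemma 4.4(2), another choice of homogeneous generators only rescales the $n$ eigenvalues.

## 5. The rectangular case

In this section $p=(\ell^n)$ with $n\ge3$. Then $M_p$ is a tensor product of $\ell$ Verma modules of $\widehat{\mathfrak{gl}}_n$. We write $a_{i+n,c}=a_{i,c}-\kappa$.

### 5.1. The Yangian action on $M_p$

Let $\mathsf Y$ be the affine Yangian of [K] with its two parameters equal to $1-\kappa/n$ and $\kappa/n$. Number its nodes $1,\dots,n$, and replace $u$ by $u+i\kappa/n$ in the generating series at node $i$. Denote the resulting generators by $x^\pm_{i,r},h_{i,r}$, and put
$$h_i(u)=1+\sum_rh_{i,r}u^{-r-1},\qquad h_{i+n}(u)=h_i(u+\kappa),\qquad\tilde h_i=h_{i,1}-\tfrac12h_{i,0}^2 .$$
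We have $[\tilde h_i,x^\pm_{i,r}]=\pm2x^\pm_{i,r+1}$.

The evaluation map $\mathrm{ev}^+_{(n+1)/2}$ of [K, Theorem 3.8] makes each tensor factor of $M_p$ a $\mathsf Y$-module. Its condition on the parameters holds because the level is $\kappa-n$. The coproduct of [Gu, GNW], in the form of [KU], then makes $M_p$ a $\mathsf Y$-module.

Use the periodic notation $E_{i,j+nm}=E_{ij}[m]$ and $E_{b+n,b'+n}=E_{b,b'}$. We need the following formulas from [K, KU], where $\square x=x\otimes1+1\otimes x$:
$$\begin{aligned}
\mathrm{ev}(x_{1,1}^+)&=\text{const}\cdot E_{1,2}+\sum_{b\le1}E_{1,b}E_{b,2},\\
\Delta(x_{1,1}^+)&=\square x_{1,1}^++\sum_{b\le1}E_{b,2}\otimes E_{1,b}-\sum_{b>1}E_{1,b}\otimes E_{b,2},\\
\Delta(\tilde h_i)&=\square\tilde h_i-\sum_{\gamma>0\text{ real}}(\alpha_i,\gamma)\,e_\gamma\otimes e_{-\gamma}.
\end{aligned}\tag{5.1}$$
The elements $x^\pm_{i,0},h_{i,0}$ act as the diagonal Chevalley generators.

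**Lemma 5.1.** *On $M_p$ we have $x^\pm_{i,r},h_{i,r}\in F_{r+1}$, and*
$$h_i(u)v=\prod_{c=1}^\ell\frac{u-a_{i+1,c}-1}{u-a_{i,c}}\;v.\tag{5.2}$$

*Proof.* By [AM], or by (W2), the algebra $\mathcal W_p$ contains fields
$$U_{ij}=\sum_cE_{ij}^{[c]},\qquad U'_{ij}=\sum_{c<c'}\sum_k:E_{ik}^{[c]}E_{kj}^{[c']}:+\ \partial(\text{a current}).$$
As in [KU], formulas (5.1) give
$$x_{1,1}^+=\text{const}\cdot U_{1,2}+\sum_{b\le1}U_{1,b}U_{b,2}-U'_{12}[0]\in F_2 .$$
The Chevalley generators lie in $F_1$. Taking commutators with them and using (4.2), we find in turn that $\tilde h_1,x^+_{2,1},\tilde h_2,\dots,\tilde h_n$ lie in $F_2$. Commutators with $\tilde h_i$ then give $x^\pm_{i,r}\in F_{r+1}$, and $h_{i,r}=[x^+_{i,r},x^-_{i,0}]\in F_{r+1}$.

For (5.2), fix $i$. Let $v_c$ be obtained from $v$ by applying $x^-_{i,0}$ in factor $c$. Put $m_c=a_{i,c}-a_{i+1,c}-1$, the eigenvalue of $h_{i,0}$ on the highest weight vector of that factor. By the evaluation formulas, $x^-_{i,1}$ acts on that vector as $a_{i,c}\,x^-_{i,0}$; see [K, §4].

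Let $\Lambda=-\frac12(\tilde h_i-v^*\tilde h_iv)$. Then $x^-_{i,r}v=\Lambda^r\sum_cv_c$, and (5.1) gives
$$\Lambda v_c=a_{i,c}v_c+m_c\sum_{c'>c}v_{c'} .$$
Write $(u-\Lambda)^{-1}\sum_cv_c=\sum_cy_cv_c$. Then $(u-a_{i,c})y_c=1+\sum_{c'<c}m_{c'}y_{c'}$. Applying $x^+_{i,0}$, the eigenvalue of $h_i(u)$ is
$$1+\sum_cm_cy_c=\prod_c\Big(1+\frac{m_c}{u-a_{i,c}}\Big).\qquad\square$$

### 5.2. The Yangian action on cohomology

By localization, $H_{p,d}$ is the space of $\mathbb K$-valued functions on the fixed points of $\mathcal P_{p,d}$. The fundamental class is the constant function $1_d$, and the intersection pairing is $(\xi,\xi')=\sum_\mu\xi(\mu)\xi'(\mu)/e(\mu)$. Put
$$D_i^\mu(u)=\prod_{\chi\in A_i}(u-\chi)\prod_{\chi\in V_i}\frac{u-\chi+1}{u-\chi}\prod_{\chi\in V_{i-1}}\frac{u-\chi}{u-\chi+1}.\tag{5.3}$$
This product telescopes to
$$D_i^\mu(u)=\prod_{\text{addable, colour }i}(u-\chi)\ \Big/\prod_{\text{removable, colour }i-1}(u-\chi+1).$$
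All factors in the last expression are distinct, since $\kappa$ is irrational.

For an addable box $\Box$ of $\mu$ with colour $i$ and content $\chi$, put
$$R^+(\mu,\Box)=\operatorname*{Res}_{u=\chi}\frac1{D_i^\mu(u)},\qquad R^-(\mu,\Box)=D_{i+1}^\mu(\chi-1)=-\operatorname*{Res}_{u=\chi}D_{i+1}^{\mu+\Box}(u-1).$$
Both are finite and nonzero. Summing over boxes of colour $i$, define
$$\begin{aligned}
(x^+_{i,r}\xi)(\mu)&=\sum_{\Box\text{ addable}}\chi^rR^+(\mu,\Box)\,\xi(\mu+\Box),\\
(x^-_{i,r}\xi)(\mu)&=\sum_{\Box\text{ removable}}\chi^rR^-(\mu-\Box,\Box)\,\xi(\mu-\Box).
\end{aligned}\tag{5.4}$$
Let $h_i(u)$ act by multiplication by $h_i^\mu(u)=D^\mu_{i+1}(u-1)/D_i^\mu(u)$. Up to normalization these are the operators given by the Hecke correspondences of [FFNR, FT]. We check directly the properties we need.

*The relations between $h$ and $x^\pm$.* Adding a box of colour $j$ and content $\chi$ multiplies $h_j^\mu$, $h_{j+1}^\mu$, $h_{j-1}^\mu$ by
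$$\frac{u-\chi-1}{u-\chi+1},\qquad\frac{u-\chi+1}{u-\chi},\qquad\frac{u-\chi}{u-\chi-1},$$
and leaves the other $h_i^\mu$ unchanged. These are the relations of [K] between $h$ and $x^\pm$, written for a single matrix entry.

*The relation $[x^+_{i,r},x^-_{j,r'}]=\delta_{ij}h_{i,r+r'}$.* An off-diagonal entry involves two distinct addable boxes of some fixed point, with colours $i,j$ and contents $\chi,\chi'$. By (5.3), the ratio of the two contributions is
$$\frac{\chi-\chi'}{\chi-\chi'+1}\cdot\frac{\chi'-\chi-1}{\chi'-\chi}=1$$
for $j=i$. It is the inverse of this for $j=i-1$, and $1$ otherwise. So the off-diagonal entries vanish.

The poles of $h_i^\mu$ are simple and lie at the contents of the addable and removable boxes of colour $i$. The residues there are $R^+R^-$ and $-R^+R^-$ respectively. The diagonal entry of the commutator is therefore the sum of the residues of $u^{r+r'}h_i^\mu(u)$, which is $h_{i,r+r'}$.

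*Adjointness.* Adding a box of colour $i$ changes (2.1) by
$$z^\chi\big(A_i^*-(1-z)(V_i^*-V_{i-1}^*)\big)+z^{-\chi}\big(zA_{i+1}-(1-z)(V_i-V_{i+1})\big)-1+z .$$
Hence $e(\mu+\Box)/e(\mu)=(-1)^\ell R^-/R^+$. It follows that
$$(x^+_{i,r}\xi,\xi')=(-1)^\ell(\xi,x^-_{i,r}\xi').\tag{5.5}$$

**Proof of Theorem B(1).** Let $\tilde{\mathsf Y}$ be the algebra defined only by commutativity of the $h_{i,r}$ and the two families of relations just checked. It is spanned by products in the order $x^-,h,x^+$. So it has at most one irreducible graded highest weight module with a given highest weight.

The functions $h_i^\mu$ determine the addable and removable boxes through their poles, and therefore determine $\mu$. Since all $R^\pm$ are nonzero, $H_p$ is an irreducible $\tilde{\mathsf Y}$-module. Its highest weight is (5.2). Thus $H_p$ is a graded subquotient of $M_p$.

Cutting each Young diagram into strips with fixed $x$ shows that $H_p$ has character
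$$\prod_{i=1}^n\prod_{b>i}\big(1-e^{\alpha_i+\dots+\alpha_{b-1}}\big)^{-\ell}.$$
This is also the character of $M_p$, so $M_p\cong H_p$. By Lemma 5.1, the Yangian acts through the modes of $\mathcal W_p$. $\square$

### 5.3. The fundamental class

Call a monomial $x^+_{i_1,r_1}\cdots x^+_{i_k,r_k}$ *low* if $\sum_j(r_j+1)<\ell k$.

**Lemma 5.2.** *Low monomials kill $1_d$, and $x^+_{i,\ell-1}1_d=1_{d-\alpha_i}$.*

*Proof.* Let $\xi$ be a polynomial of degree at most $g$ in $a$ and the contents, symmetric in the contents of each colour. By the residue theorem, $(x^+_{i,r}\xi)(\mu)$ is the coefficient of $u^{-1}$ at infinity in
$$u^r\,\xi(V_1,\dots,V_i\cup\{u\},\dots,V_n)/D_i^\mu(u).$$
By (5.3), $1/D_i^\mu(u)=u^{-\ell}(1+\sum_{j\ge1}g_ju^{-j})$, where $g_j$ is such a polynomial of degree at most $j$. So $x^+_{i,r}\xi$ is such a polynomial of degree at most $g+r+1-\ell$. Both claims follow. $\square$

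**Lemma 5.3.** *Let $\ell\ge3$ and $d\ne0$. If $\eta\in H_{p,d}$ is killed by all low monomials and all $x^+_{i,\ell-1}$, then $\eta=0$.*

*Proof.* Suppose $\eta\neq0$. Substitute $a_{i,c}\mapsto a_{i,c}+c/t$, and rescale $\eta$ so that it has a nonzero limit $\eta^0$ at $t=0$. Grouping the diagrams by $c$ identifies $H_p$ with a tensor product of $\ell$ copies of $H_{(1^n)}$. By Theorem B(1), each factor is an irreducible Verma module of $\widehat{\mathfrak{gl}}_n$ with the evaluation action. A superscript $[c]$ denotes an operator on factor $c$.

The function $D_i^\mu$ is a product of $\ell$ factors, one for each $c$. At a content from group $c$, the factor of a group $c'\ne c$ equals $(c-c')t^{-1}(1+O(t))$. For a polynomial $P=\sum P_ru^r$, write $x_i^+(P)=\sum P_rx^+_{i,r}$. Put
$$P_c(u)=\prod_{c'\ne c}(u-c'/t),\qquad \hat P_c(u)=(u-c/t)\,P_c(u)^2/P_c(c/t).$$
These have degrees $\ell-1$ and $2\ell-1$. By (5.4), as $t\to0$,
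$$x_i^+(P_c)\to x_{i,0}^{+[c]},\qquad x_1^+(\hat P_c)\to x_{1,1}^{+[c]},\qquad t^{1-\ell}x_{i,0}^+\to\sum_c\nu_c\,x_{i,0}^{+[c]},\tag{5.6}$$
where $\nu_c=\prod_{c'\ne c}(c-c')^{-1}$.

The first limit shows that $\eta^0$ is killed by the raising operators of each copy of $\widehat{\mathfrak{sl}}_n$. Fix $c$. For $m\ge1$, the vector
$$\eta_m=E^{[c]}_{ii}[m]\eta^0=\frac1n\sum_jE^{[c]}_{jj}[m]\eta^0$$
is independent of $i$ and is killed by the same raising operators. By (5.1),
$$x_{1,1}^{+[c]}\eta^0=\sum_{m\ge1}E_{12}^{[c]}[-m]\,\eta_m.\tag{5.7}$$

A product of $k-1$ operators $x^+_{i,0}$ with $x_1^+(\hat P_c)$ is a combination of low monomials when $k\ge3$, because $2\ell-1<(\ell-1)k$. The element $E_{21}[m]$ is a Lie polynomial of length $nm-1\ge2$ in the $x^+_{i,0}$. Passing to the limit by (5.6), we see that $\sum_{c'}\nu_{c'}^{nm-1}E_{21}^{[c']}[m]$ kills (5.7). The terms with $c'\ne c$ kill it individually, so $E_{21}^{[c]}[m]$ does too.

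If some $\eta_m\ne0$, take the largest such $m$. Applying $E_{21}^{[c]}[m]$ to (5.7) gives
$$\big(E_{22}^{[c]}[0]-E_{11}^{[c]}[0]+m(\kappa-n)\big)\eta_m=0 .$$
The operator on the left has eigenvalues in $a_{2,c}-a_{1,c}+\mathbb C$, so it is invertible. Hence all $\eta_m$ vanish.

Thus $\eta^0$ is killed by all raising operators of all copies of $\widehat{\mathfrak{gl}}_n$. Since $d\ne0$, this contradicts irreducibility. $\square$

**Proof of Theorem B(2).** Here $\delta_p^\pm(d)=\ell\sum_id_i$. By Lemmas 5.1 and 4.4, low monomials kill $w$, and $x^+_{i,\ell-1}w=c_i^+w$ for some $c_i^+\in\mathbb C$. By induction on $d$, Lemmas 5.2 and 5.3 give
$$w_d=\prod_i(c_i^+)^{d_i}\,1_d .$$
Each $c_i^+$ is nonzero because $w_{\alpha_i}\ne0$.

Represent $w^*$ by a vector using the intersection pairing. By (5.5) this vector satisfies conditions of the same form. So $w^*=\prod_i(c_i^-)^{d_i}(1_d,\cdot\,)$ on $H_{p,d}$, with $c_i^-\ne0$. $\square$

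Since $(1_d,1_d)=Z_{p,d}$, Theorem A holds for $p=(\ell^n)$ with $\ell,n\ge3$.

## 6. Proof of Theorem A

Let $n\ge2$, and let $p'$ be obtained from $p$ by adding a cell $\star$ to row $i$. We consider two cases.

- **Case I.** All $p_j\ge1$.
- **Case II.** $i=n$, $p_n=0$, and $p_1,\dots,p_{n-1}\ge2$. Here we use only degrees with $d_n=d_{n-1}$.

In Case II we identify $p$ with the shorter composition $(p_1,\dots,p_{n-1})$, whose last basis vector is $\alpha_{n-1}+\alpha_n$. The $W$-algebras, the Verma modules and the functions $\delta^\pm$ agree.

The partition functions agree as well. Each box $(x,y)$ of colour $n$ has a predecessor $(x,y-1)$ of colour $n-1$ with the same content. So $d_n=d_{n-1}$ forces $V_n=V_{n-1}$. Deleting the boxes of colour $n$ is then a bijection of fixed points that preserves (2.1).

**Lemma 6.1.** *In both cases,*
$$\lim_{a_\star\to\infty}a_\star^{d_i+d_{i-1}}Z_{p',d}=(-1)^{d_i}Z_{p,d}.$$

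*Proof.* Consider a fixed point whose diagram at $\star$ has degree $\gamma$. The character (2.1) is a sum over ordered pairs of cells. The pairs not involving $\star$ contribute $(\delta_p^++\delta_p^-)(d-\gamma)$ exponents, and the pair $(\star,\star)$ contributes $\gamma_i+\gamma_{i-1}$. None of these depend on $a_\star$.

The remaining exponents have the form $\pm a_\star+O(1)$. Their number is
$$d_i+d_{i-1}+\sum_j\gamma_j(p_j+p_{j+1})-\gamma_i-\gamma_{i-1}\ \ge\ d_i+d_{i-1}+\sum_j\gamma_j,$$
since $p_j+p_{j+1}\ge2$ and $n\geq 2$. So only $\gamma=0$ survives in the limit. In that case $d_i$ of these exponents are $-a_\star+O(1)$ and $d_{i-1}$ are $a_\star+O(1)$. $\square$

**Lemma 6.2.** *In both cases there are constants $\theta_j\in\mathbb C$, indexed by the nonempty rows of $p$, such that*
$$\lim_{a_\star\to\infty}a_\star^{d_i+d_{i-1}}\,w'^*(w'_d)=\prod_j\theta_j^{d_j}\;w^*(w_d).$$

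*Proof.* Let $X_I^-$ and $X_J^+$ now denote the ordered monomials of degrees $-d$ and $d$ in the generators of $\bar{\mathcal W}=\mathcal W_p\otimes\mathcal H\otimes\mathcal B$. We first show that
$$\Delta_I\le\delta_p^-(d),\qquad\Delta_J\le\delta_p^+(d),\tag{6.1}$$
with equality only for the top monomials of $\mathcal W_p$.

In Case I, a mode of $\mathcal B$ of degree $\pm\gamma$ has weight $\frac12<1\le\delta_p^\pm(\gamma)$. A nonzero mode of $\mathcal H$ has weight $1<N\le\delta_p^\pm(\gamma)$. Together with Section 4.3, this proves the claim.

In Case II, replace $\delta_p^\pm(\gamma)$ by $\delta_p^\pm(\gamma)\pm(\gamma_{n-1}-\gamma_n)$. The new functions are at least $1$ on every $\alpha_j$. They agree with the old ones on $d$ and on the degrees of all modes of $\mathcal W_p\otimes\mathcal H$. So the same argument applies.

Put $a_\star=t^{-2}$, and replace each generator by its lift (3.3). Expand the product $\tilde X_J^+$ and apply the degree bound of Section 4.3, for $p'$, to each term. Do the same for $\tilde X_I^-$. This gives
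$$v'^*\tilde X_J^+w'=t^{2(\delta_{p'}^+(d)-\Delta_J)}\big(\theta_J^++O(t)\big),\qquad w'^*(\tilde X_I^-v')=t^{2(\delta_{p'}^-(d)-\Delta_I)}\big(\theta_I^-+O(t)\big).$$
The constants $\theta^\pm$ are the sums of the leading parts $\sigma_k$ of the terms, evaluated at $a_\star=1$ with all other $a_{j,c}=0$. By Lemma 4.4(1), the constant of a monomial is the product of the constants of its factors.

By Lemma 4.2, the Gram matrix of the lifted monomials is $\bar G+O(t)$, with $\bar G$ invertible. The lifted monomials are therefore bases, and we can compute $w'^*(w'_d)$ in them. Since
$$(\delta_{p'}^++\delta_{p'}^-)(d)=(\delta_p^++\delta_p^-)(d)+d_i+d_{i-1},$$
we obtain
$$a_\star^{d_i+d_{i-1}}\,w'^*(w'_d)=\sum_{I,J}t^{2(\delta_p^-(d)-\Delta_I)+2(\delta_p^+(d)-\Delta_J)}\Big(\theta_I^-\,(\bar G^{-1})_{IJ}\,\theta_J^++O(t)\Big).$$
By (6.1), only the term with $I$ and $J$ both top survives at $t=0$.

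The matrix $\bar G$ is block diagonal, with blocks indexed by the ways of dividing $d$ among the three tensor factors. Its inverse therefore has (top, top) entry $w^*(w_d)$. By multiplicativity, $\theta^-_{\rm top}\theta^+_{\rm top}=\prod_j\theta_j^{d_j}$, where $\theta_j$ is the product of the constants of the $j$-th top raising and top lowering modes. $\square$

Suppose that Theorem A holds for $p'$, with constants $c'_j$. Lemmas 6.1 and 6.2 give
$$\prod_j\theta_j^{d_j}\;w^*(w_d)=(-1)^{d_i}\prod_j(c_j')^{d_j}\,Z_{p,d}.$$
For a composition with positive parts, the one-box coefficients $Z_{p,\alpha_j}$ are nonzero. Indeed, by (2.1) exactly one summand has a pole along $\chi'-\chi+1=0$, where $\chi\in A_j$ and $\chi'\in A_{j+1}$ come from distinct cells. Hence all $\theta_j\ne0$, and Theorem A holds for $p$.

It remains to reach every composition.

- If $n\ge3$, choose $\ell\ge\max(3,p_1,\dots,p_n)$. Start from $(\ell^n)$, treated in Section 5, and remove cells one at a time by Case I.
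- If $n=2$, choose $\ell\ge\max(2,p_1,p_2)$. Pass from $(\ell,\ell,1)$ to $(\ell,\ell)$ by Case II, and then use Case I.
- If $n=1$, pass from $(N,1)$ to $(N)$ by Case II. This recovers the identity of [SV, MO].

This proves Theorem A. $\blacksquare$
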